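\documentclass[a4paper,11pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amssymb,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem*{remark}{Remark}

\DeclareMathOperator\Tr{Tr}
\DeclareMathOperator\Hess{Hess}
\DeclareMathOperator\Cov{Cov}
\DeclareMathOperator\supp{supp}
\newcommand{\E}{\mathbb E}
\newcommand{\T}{\mathbb T}
\newcommand{\Z}{\mathbb Z}
\newcommand{\n}{\mathbf n}
\newcommand{\w}{\mathbf w}
\newcommand{\bP}{\mathbf P}
\newcommand{\bE}{\mathbf E}
\newcommand{\K}{\mathcal K}
\newcommand{\sH}{\mathsf H}

\begin{document}
\title[The area law at the Ising quantum critical point]{The area law at the quantum critical point of the square-lattice Ising model}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the area law for the ground state of the nearest-neighbour transverse-field Ising model on the square lattice at its quantum critical point. When a domain is cut along a lattice axis of symmetry, the entanglement entropy and all R\'enyi entropies of order at least $1/2$ are bounded by a constant times the perimeter, uniformly up to and including the critical coupling. By stochastic positivity, the entropy is expressed through the number of random current clusters that wind around the cut. The infrared bound controls this number only up to a logarithm. We remove the logarithm with a new inequality, valid for every Ising ferromagnet, which bounds the weight of thin clusters in terms of the Hessian of the effective interaction along a Polchinski flow.
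\end{abstract}

\maketitle

\section{Introduction}

Much of what is rigorously known about quantum ground states comes from representing them by classical systems with an additional, imaginary time direction. This works well for correlation functions. Entropies are less accessible, because they are not expectation values of local observables.

Let $\rho_A$ be the restriction of a ground state to a region $A$. Its R\'enyi and von Neumann entropies are
\[
S_\alpha(\rho_A)\equiv\frac{1}{1-\alpha}\log\Tr\rho_A^\alpha \ , \qquad S_1(\rho_A)\equiv-\Tr\rho_A\log\rho_A \ .
\]
They are non-increasing in $\alpha$. For a pure state, $2S_1$ is the Araki relative entropy between the state and the product of its two marginals, and $S_{1/2}$ is the logarithmic negativity. The \emph{area law} asserts that the entropy grows at most like the boundary of $A$~\cite{ECP}.

In one dimension, the area law fails by a logarithm at a conformal critical point~\cite{CC}. In two dimensions it is expected to survive, although the spectral gap closes. The standard interacting example is the transverse-field Ising model on the square lattice, where the area law is the starting point for the field-theoretic and numerical study of universal corrections~\cite{IM,MFS}. To our knowledge, it has not been proved.

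Recently, D'Angelo~\cite{DA} bounded the Araki relative entropy of equilibrium states in quantum field theory in two steps. Stochastic positivity first turns the entropy into a classical free energy. This is then estimated through the Hessian of the effective interaction along the Polchinski flow, in the manner of Bauerschmidt, Bodineau, and Dagallier~\cite{BBD}. Here we use the same two steps to prove the area law at the Ising quantum critical point.

\subsection{The quantum Ising model and stochastic positivity}

For a finite $\Lambda\subset\Z^2$, or a discrete torus, consider
\[
H\equiv-J\sum_{\{x,y\}\subset\Lambda,\ x\sim y}\sigma^3_x\sigma^3_y-\sum_{x\in\Lambda}\sigma^1_x \ , \qquad J\geq0 \ ,
\]
where $\sigma^1,\sigma^3$ are Pauli matrices. The ground state $\Omega$ is unique, and positive in the $\sigma^3$ basis. The \emph{critical coupling} $J_c\in(0,\infty)$ is the threshold for spontaneous magnetisation in the ground state on $\Z^2$~\cite{BG}.

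Let $R(x_1,x_2)\equiv(1-x_1,x_2)$. We take a finite set $A\subset\{x_1\geq1\}$ and set $\Lambda\equiv A\cup RA$. The set of edges of $\Z^2$ with exactly one endpoint in $A$ is denoted by $\partial A$.

A Feynman-Kac formula expresses $S_{1/2}(\rho_A)$ through the partition functions of a classical ferromagnet and of a double cover of it (Prop.~\ref{prop:FK}). In the random current representation, their ratio is governed by the clusters that wind around the cut (Prop.~\ref{prop:decomposition}). Each such cluster meets the time-zero plane. Counting it once for each of its sites in that plane gives
\begin{equation}\label{eq:crude}
S_{1/2}(\rho_A)\leq\sum_{x\in A}g(2x_1-1) \ ,
\end{equation}
where $g(r)$ is the equal-time two-point function at distance $r$ along an axis. The infrared bound gives $g(r)=O(1/r)$. For a square of side $L$, Eq.~\eqref{eq:crude} therefore yields only $O(L\log L)$.

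We do not improve the decay of $g$. We show instead that Eq.~\eqref{eq:crude} overcounts, because a winding cluster which passes through one site of the time-zero plane usually passes through many.

\subsection{Polchinski equation and the entropy bound}\label{sec:intro-flow}

Consider an Ising ferromagnet in zero field on a finite graph with vertex set $X$. Let $a:X\to[0,\infty)$ have support $Q$, and write $a(U)\equiv\sum_{u\in U}a_u$. On $\mathbb R^Q$, introduce the covariance $C_t\equiv t\,\mathrm{diag}(1/a_u)$, $t>0$, and the field
\[
\varphi_t\equiv\sigma|_Q+\zeta_t \ ,
\]
where $\zeta_t$ is an independent centred Gaussian vector with covariance $C_t$. The density $e^{-V_t}$ of $\varphi_t$ solves a heat equation, so that $V_t$ satisfies the Polchinski equation
\[
\partial_tV_t=\tfrac12\Delta_{\dot C_t}V_t-\tfrac12\dot C_t(\nabla V_t,\nabla V_t) \ .
\]
The fluctuations that remain at scale $t$ are measured by
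\[
\Sigma_t(x,y)\equiv\E\Cov(\sigma_x,\sigma_y\mid\varphi_t) \ , \qquad x,y\in X \ .
\]
Differentiating $V_t$ twice gives $\Sigma_t=C_t-C_t\,\E[\Hess V_t(\varphi_t)]\,C_t$ on $Q\times Q$.

Our first result relates this matrix to the geometry of random currents. Let $\bE^{xy}$ be the expectation for the sum of two independent currents, one with sources $x,y$ and one without sources, and let $\K(x)$ be the cluster of $x$ (see Sec.~\ref{sec:currents}).

\begin{theorem}[Hessian bound on thin clusters]\label{thm:flow}
For every $t>0$ and all $x,y\in X$,
\begin{equation}\label{eq:flow}
\langle\sigma_x\sigma_y\rangle\,\bE^{xy}\left[e^{-a(\K(x))/t}\right]\leq\Sigma_t(x,y) \ .
\end{equation}
Moreover, $(f,\Sigma_tf)\leq(f,C_tf)$ for every real $f$ supported in $Q$.
\end{theorem}

The second assertion is a known estimate~\cite{EM}. Unlike the multiscale Bakry-\'Emery criterion of Refs.~\cite{BBD,DA}, it concerns only the average of the Hessian, and it does not deteriorate at a critical point. Combined with Eq.~\eqref{eq:flow}, it shows that clusters with few sites in $Q$ carry a bounded part of the susceptibility in $Q$, however large the latter is. The application to the quantum Ising model is our main result.

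\begin{theorem}[Area law]\label{thm:area}
There is a constant $c<\infty$ such that, for every $0\leq J\leq J_c$, every finite $A\subset\{x_1\geq1\}$ and every $\alpha\geq\frac12$, the ground state on $A\cup RA$ satisfies
\[
S_\alpha(\rho_A)\leq c\,|\partial A| \ .
\]
In particular, at $J=J_c$ the entanglement entropy between the two halves of a square of side $2L$ is at most $6cL$.
\end{theorem}

\subsection{Bibliographical remarks and outlook}

For gapped systems, the area law was proved in one dimension by Hastings~\cite{H}, and a proof in two dimensions appears in the recent preprint~\cite{OAI}. The constants depend on the gap, so these results give no information at $J_c$. Moreover, Kuwahara~\cite{Ku} showed that in two dimensions a gap alone does not imply an area law for any $\alpha<1$. Grimmett, Osborne, and Scudo~\cite{GOS} used a graphical representation to bound the entanglement of the Ising chain in a strong transverse field.

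Without a gap, area laws are known for harmonic lattices~\cite{CEP} and for critical models whose ground state is an exact tensor network~\cite{VWPC}. Swingle and McGreevy~\cite{SM} gave a scaling argument for general critical points. The rigorous thermodynamic bounds of Brand\~ao and Cramer~\cite{BC} assume a power law for the specific heat, and exceed the area by a power of the size; see also Garratt and Abanin~\cite{GA}. Theorem~\ref{thm:area} has no such hypothesis and no correction to the area.

Several ingredients come from earlier work. The cone in Prop.~\ref{prop:FK} is the replica geometry~\cite{CC} at order $1/2$. Random currents are used as in Refs.~\cite{A,AF}, and currents folded by a symmetry appear in Ref.~\cite{ADTW}. Ising models on graph covers were studied by Ruozzi~\cite{Ru} and by Watanabe~\cite{W}, who also gives a positive expansion for two-sheeted covers. The idea that a marginal first-moment bound can be improved because intersections come in large groups is due to Aizenman and Duminil-Copin~\cite{ADC}. They implement it with a mixing theorem, in place of which we use Theorem~\ref{thm:flow}. The combination of infrared bounds with double commutators goes back to Refs.~\cite{DLS,KLS}, and Gaussian filters are used as in Ref.~\cite{HK}. Polynomial one-arm bounds for the classical three-dimensional model were recently obtained in Ref.~\cite{arm}. We need only a version for sourceless currents, uniform in the time discretisation, and prove it directly (Lemma~\ref{lemma:arm}).

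The symmetry of the cut is essential to our argument. General regions, the ordered phase $J>J_c$ and orders $\alpha<1/2$ are not treated here. We have made no attempt to optimise constants or exponents.

\section{Stochastic positivity and the Feynman-Kac formula}

This section fixes the classical models that represent the ground state. Details on the path integral can be found in Refs.~\cite{Bj,BG}.

\subsection{Ferromagnets}

Consider a finite graph with vertex set $X$ and couplings $J_e\geq0$. For $P\subset U\subset X$, set
\[
Z^P(U)\equiv2^{-|U|}\sum_{\sigma\in\{\pm1\}^U}\ \prod_{u\in P}\sigma_u\ \exp\Big(\sum_{e=\{u,v\}\subset U}J_e\sigma_u\sigma_v\Big) \ , \qquad Z\equiv Z^\emptyset \ .
\]
We write $xy$ for $\{x\}\triangle\{y\}$ and $G_U(x,y)\equiv Z^{xy}(U)/Z(U)$. By convention, $G_U(x,y)=0$ unless $x,y\in U$. By the Griffiths inequalities, for $D\subset U$,
\begin{equation}\label{eq:Griffiths}
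G_U(x,y)\quad\text{and}\quad\frac{Z(U)}{Z(U\setminus D)}\quad\text{are non-decreasing in the couplings and in }U \ .
\end{equation}
For the second quantity, note that it is the expectation of $\prod_{e\cap D\neq\emptyset}e^{J_e\sigma_u\sigma_v}$ in the model with these edges deleted, and expand the exponentials.

\subsection{Euclidean graphs}

Let $\epsilon^{-1}$ and $\beta$ be positive integers. On $\Z^2\times\epsilon\Z$, give the spatial edges the coupling $\epsilon J$ and the temporal edges the coupling $-\frac12\log\tanh\epsilon$. The Boltzmann weight of a temporal edge is then proportional to the matrix $e^{\epsilon\sigma^1}$. We identify $x$ with $(x,0)$, and use three graphs.

The first, $\Gamma$, is induced on $\Lambda\times(\epsilon\Z\cap[-\beta,\beta])$, except that the edges between $A$ and $RA$ at time zero are removed. The map
\[
\theta(x,\tau)\equiv(Rx,-\tau)
\]
is an automorphism of $\Gamma$ that fixes no vertex and no edge.

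The second is the quotient $\Gamma_0\equiv\Gamma/\theta$. It consists of the part of $\Gamma$ over $A$, together with a \emph{twisted} edge of coupling $\epsilon J$ between $(x,\tau)$ and $(x,-\tau)$, for each $x\in A$ with $x_1=1$ and each $\tau>0$.

The third is the torus $\T\equiv(\Z/N\Z)^2\times(\epsilon\Z/4\beta\Z)$, with $N$ even and large. It contains $\Gamma$ as a subgraph and is invariant under $\theta$.

Throughout, $\lim$ and $\limsup$ refer to $\epsilon\to0$, $\beta\to\infty$ and $N\to\infty$, taken in this order.

\begin{proposition}[Probabilistic representation of the entropy]\label{prop:FK}
We have
\[
S_{1/2}(\rho_A)=\lim\,\log\frac{Z(\Gamma_0)^2}{Z(\Gamma)} \ .
\]
\end{proposition}

\begin{proof}
For $\sigma\in\{\pm1\}^\Lambda$, let $\psi(\sigma)$ be the sum of the Boltzmann weights of the half $\tau\geq0$ of $\Gamma$, with the spins at time zero equal to $\sigma$ and the couplings at time zero halved. By the Lie-Trotter formula and the positivity of $\Omega$, $\psi/\|\psi\|\to\Omega$.

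Regard $\psi$ as a matrix with indices $\sigma|_A$ and $(\sigma\circ R)|_A$. Write the weight of each edge between $A$ and $RA$ as $\cosh(\epsilon J)+\sinh(\epsilon J)\sigma_u\sigma_v$ and expand. This exhibits $\psi$ as a sum of matrices $\xi\xi^T$ with non-negative coefficients. Hence $\Omega$ is a positive semidefinite matrix. Since $\rho_A=\Omega^2$, we get $S_{1/2}(\rho_A)=2\log\Tr\Omega$.

Finally, $\|\psi\|^2=2^{|\Gamma|}Z(\Gamma)$. Configurations on $\Gamma_0$ are $\theta$-invariant configurations on $\Gamma$, so that $\Tr\psi=2^{|\Gamma|/2}Z(\Gamma_0)$.
\end{proof}

\section{Random currents and the decomposition of the entropy}\label{sec:currents}

A \emph{current} on $U\subset X$ assigns an integer $\n_e\geq0$ to each edge in $U$. Its set of \emph{sources} $\partial\n$ consists of the vertices $u$ for which $\sum_{e\ni u}\n_e$ is odd. Its \emph{clusters} are the connected components of the graph on $U$ with edges $\{e:\n_e>0\}$. We denote their number by $k(\n)$ and the cluster of $x$ by $\K(x)$. Expanding the exponentials gives
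\[
Z^P(U)=\sum_{\partial\n=P}w(\n) \ , \qquad w(\n)\equiv\prod_e\frac{J_e^{\n_e}}{\n_e!} \ .
\]
With $|\n|\equiv\sum_e\n_e$, we also set
\[
\w(\n)\equiv2^{|\n|-|U|+k(\n)}\,w(\n) \ .
\]
This weight factorises over clusters.

\subsection{Double covers}

Labels $s_e\in\Z/2\Z$ define a double cover with vertex set $U\times\Z/2\Z$, in which $e=\{u,v\}$ lifts to the two edges $\{(u,i),(v,i+s_e)\}$. The \emph{flux} of a cluster is the sum of $s_e\n_e$ over its edges, modulo $2$. The next lemma holds for arbitrary real couplings.

\begin{lemma}\label{lemma:lift}
Let $P_0,P_1\subset U$. Consider the currents on the cover which project to $\n$ and have sources $(P_0\times\{0\})\cup(P_1\times\{1\})$. Their total weight is $\w(\n)$ if $\partial\n=P_0\triangle P_1$ and every cluster $\K$ of $\n$ has flux $|P_1\cap\K|$ modulo $2$. Otherwise it is zero.
\end{lemma}

\begin{proof}
Orient the edges, and replace $e$ by $\n_e$ distinguishable strands. The total weight is $w(\n)$ times the number of ways to lift the strands so as to produce the given sources. A lift assigns to each strand the sheet $i\in\Z/2\Z$ of its tail; its head is then on the sheet $i+s_e$.

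The source conditions on the sheet $1$ form a linear system over $\Z/2\Z$. Its matrix is the incidence matrix of the strands, which has rank $|U|-k(\n)$. The system is solvable exactly when its right-hand side sums to zero on each cluster, which is the flux condition. It then has $2^{|\n|-|U|+k(\n)}$ solutions. Given these conditions, those on the sheet $0$ are equivalent to $\partial\n=P_0\triangle P_1$.
\end{proof}

\subsection{Double currents}

For $s\equiv0$, Lemma~\ref{lemma:lift} is the switching lemma~\cite{A}. The \emph{double current} on $U$ has law $\bP_U(\n)\equiv\w(\n)1\{\partial\n=\emptyset\}/Z(U)^2$. The law $\bP^{xy}$ in Theorem~\ref{thm:flow} is $\w(\n)1\{\partial\n=xy\}/(Z^{xy}(X)Z(X))$. For $e=\{y,u\}$, we have
\begin{equation}\label{eq:switch}
\bP_U(y\in\K(x))=G_U(x,y)^2 \ , \qquad
\bE_U\big[\n_e1\{y\in\K(x)\}\big]=2J_e\,G_U(x,y)\,G_U(x,u) \ .
\end{equation}
The first identity is the case $P_0=P_1=xy$. For the second, remove one strand of $e$ from either of the two currents. This produces the factor $2J_e$ and the sources $yu$, and it does not change the clusters. Then take $P_0=xu$ and $P_1=xy$.

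Given a set of \emph{marks} $M\subset X$, let $D_M$ be the union of the clusters that meet $M$. By factorisation,
\begin{equation}\label{eq:law-D}
\bP_X(D_M=D)=W_M(D)\left(\frac{Z(X\setminus D)}{Z(X)}\right)^2 \ , \qquad D\supset M \ ,
\end{equation}
where $W_M(D)$ is the $\w$-weight of the sourceless currents on $D$ all of whose clusters meet $M$. Given $D_M=D$, the rest of the current has law $\bP_{X\setminus D}$. Decomposing $\bP^{xy}$ in the same way gives
\begin{equation}\label{eq:marked}
G^M(x,y)\equiv\bE_X\big[G_{X\setminus D_M}(x,y)\big]=G_X(x,y)\,\bP^{xy}\big(\K(x)\cap M=\emptyset\big) \ .
\end{equation}

\subsection{Odd clusters}

The graph $\Gamma$ is the double cover of $\Gamma_0$ with $s_e=1$ exactly on the twisted edges. We call a cluster on $\Gamma_0$ \emph{even} or \emph{odd} according to its flux. Every odd cluster of a sourceless current meets $A\times\{0\}$. Otherwise, its flux would be the total current between its parts with $\tau>0$ and $\tau<0$, which is even.

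For $U\subset\Gamma_0$, let $\tilde Z(U)$ and $\tilde G_U$ refer to the subgraph of $\Gamma$ induced on $U\cup\theta U$. By Lemma~\ref{lemma:lift}, $\tilde Z(U)$ is the $\w$-weight of the sourceless currents on $U$ without odd clusters. Define a finite measure on the currents on $U$ by
\[
\nu_U(\n)\equiv\frac{\w(\n)}{\tilde Z(U)}\,1\{\partial\n=\emptyset,\ \n\text{ has exactly one odd cluster}\} \ ,
\]
and call that cluster $\K_*$. For an untwisted edge $e=\{u,v\}\subset U$,
\begin{equation}\label{eq:nu}
\nu_U(u\in\K_*)=\tilde G_U(u,\theta u) \ , \qquad
\nu_U\big(\n_e1\{u\in\K_*\}\big)=2J_e\,\tilde G_U(v,\theta u) \ .
\end{equation}
The first identity is Lemma~\ref{lemma:lift} with $P_0=P_1=\{u\}$. The second follows by removing one strand of $e$ or $\theta e$ from the lifted current.

For $\lambda\in(0,1]$, let $\bP_\lambda$ be the probability measure on the sourceless currents on $\Gamma_0$ proportional to $\w(\n)\lambda^{o(\n)}$, where $o(\n)$ is the number of odd clusters. Let $Y$ be the union of the odd clusters.

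\begin{proposition}[Decomposition of the entropy]\label{prop:decomposition}
We have
\begin{equation}\label{eq:decomposition}
\log\frac{Z(\Gamma_0)^2}{Z(\Gamma)}=\int_0^1\bE_\lambda\big[\nu_{\Gamma_0\setminus Y}(1)\big]\,d\lambda \ .
\end{equation}
Moreover, for every set of vertices $B$,
\begin{equation}\label{eq:Y}
\bP_\lambda(Y\cap B\neq\emptyset)\leq\max_U\,\nu_U(\K_*\cap B\neq\emptyset) \ .
\end{equation}
\end{proposition}

\begin{proof}
Let $F(\lambda)$ be the normalisation of $\bP_\lambda$. By Lemma~\ref{lemma:lift}, $F(1)=Z(\Gamma_0)^2$ and $F(0)=Z(\Gamma)$. Let $W_\lambda(Y_0)$ be the sum of $\w(\n)\lambda^{o(\n)}$ over the sourceless currents on $Y_0$ with only odd clusters. Then $\bP_\lambda(Y=Y_0)=W_\lambda(Y_0)\tilde Z(\Gamma_0\setminus Y_0)/F(\lambda)$.

Let $\chi\geq0$ be a function of a cluster. Singling out one odd cluster, and summing over the union $Y_0$ of the others, gives
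\[
\bE_\lambda\sum_{\K\text{ odd}}\chi(\K)=\lambda\,\bE_\lambda\big[\nu_{\Gamma_0\setminus Y}(\chi(\K_*))\big] \ .
\]
For $\chi=1$ the left-hand side is $\lambda F'(\lambda)/F(\lambda)$, which proves Eq.~\eqref{eq:decomposition}. The choice $\chi(\K)=1\{\K\cap B\neq\emptyset\}$ proves Eq.~\eqref{eq:Y}.
\end{proof}

Since $\K_*$ meets $A\times\{0\}$, Eqs.~\eqref{eq:nu} and~\eqref{eq:Griffiths} give $\nu_U(1)\leq\sum_{x\in A}G_\T(x,Rx)$. In the limit, this proves Eq.~\eqref{eq:crude}.

\section{Polchinski equation and proof of Theorem \ref{thm:flow}}

We return to the setting of Sec.~\ref{sec:intro-flow}. Conditionally on $\varphi_t$, the spins form an Ising model in a random field. Its covariance has an expansion over clusters with non-negative terms, whatever the signs of the field, and this allows us to average over the field.

\begin{proof}[Proof of Theorem \ref{thm:flow}]
Set $h\equiv C_t^{-1}\varphi_t$ on $Q$ and $h\equiv0$ elsewhere. Since $\sigma_u^2=1$, the law of $\sigma$ given $\varphi_t$ is the Ising measure in the field $h$. Let $Z_h(U)$ be defined as $Z(U)$, with the additional factor $\exp(\sum_{u\in U}h_u\sigma_u)$.

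Add a vertex $\mathfrak g$, joined to each $u$ by an edge of coupling $h_u$, so that $Z_h(U)=Z(U\cup\{\mathfrak g\})$. On $X\cup\{\mathfrak g\}$, Lemma~\ref{lemma:lift} gives
\[
Z^{xy}Z-Z^{x\mathfrak g}Z^{y\mathfrak g}=\sum_{\partial\n=xy}\w(\n)\,1\{\mathfrak g\notin\K(y)\} \ .
\]
We sum over the cluster of $y$, which contains $x$, and obtain
\begin{equation}\label{eq:cov}
\Cov(\sigma_x,\sigma_y\mid\varphi_t)=\sum_{\K\subset X,\ \K\ni x,y}W^{xy}(\K)\left(\frac{Z_h(X\setminus\K)}{Z_h(X)}\right)^2 \ .
\end{equation}
Here $W^{xy}(\K)$ is the $\w$-weight of the currents on $\K$ with sources $xy$ and a single cluster. It is non-negative and does not depend on $h$.

Let $\gamma$ be the law of $C_t^{-1}\zeta_t$. The law of $h$ has density $e^{-a(X)/2t}Z_h(X)/Z(X)$ with respect to $\gamma$, and $\int Z_h(U)\,d\gamma(h)=e^{a(U)/2t}Z(U)$. Therefore,
\[
\E\,\frac{Z_h(X\setminus\K)}{Z_h(X)}=e^{-a(\K)/2t}\,\frac{Z(X\setminus\K)}{Z(X)} \ .
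\]
Applying Jensen's inequality to each term of Eq.~\eqref{eq:cov},
\[
\Sigma_t(x,y)\geq\sum_{\K\ni x,y}e^{-a(\K)/t}\,W^{xy}(\K)\left(\frac{Z(X\setminus\K)}{Z(X)}\right)^2 \ ,
\]
which is Eq.~\eqref{eq:flow}. Finally, the conditional expectation minimises the mean square error, so that $(f,\Sigma_tf)\leq\E[(f,\sigma-\varphi_t)^2]=(f,C_tf)$.
\end{proof}

We use the theorem in the following form. Let $M$ contain each $u\in Q$ independently with probability $1-e^{-a_u/t}\leq a_u/t$, and let $\E_M$ denote the average over $M$. By Eq.~\eqref{eq:marked},
\begin{equation}\label{eq:flow-marks}
\E_M\,G^M(x,y)\leq\Sigma_t(x,y) \ .
\end{equation}
The right-hand side is the correlation of $\sigma_y$ with a local observable. For $f\geq0$ supported in $Q$, define
\[
O_f(\sigma)\equiv(f,\sigma)-\E\big[\,\E[(f,\sigma)\mid\varphi_t]\ \big|\ \sigma\big] \ .
\]

\begin{lemma}\label{lemma:O}
The function $O_f$ depends only on $\sigma|_Q$, and
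\[
\sum_xf(x)\Sigma_t(x,y)=\langle O_f\sigma_y\rangle \ , \qquad \langle O_f^2\rangle\leq(f,C_tf) \ , \qquad |O_f|\leq2\|f\|_1 \ .
\]
Moreover, $(f,\sigma)-O_f$ is increasing, and $0\leq\langle O_f\Phi\rangle\leq\langle(f,\sigma)\Phi\rangle$ for every increasing function $\Phi$ of the spins.
\end{lemma}

\begin{proof}
We have $O_f=\E[\xi\mid\sigma]$ with $\xi\equiv(f,\sigma)-\E[(f,\sigma)\mid\varphi_t]$. Hence
\[
\langle O_f\Phi\rangle=\E\Cov((f,\sigma),\Phi\mid\varphi_t) \ , \qquad \langle O_f^2\rangle\leq\E\,\xi^2=(f,\Sigma_tf) \ .
\]
This gives the first claims. By the FKG inequality in the field $h$, the covariance above is non-negative for increasing $\Phi$, and $\E[(f,\sigma)\mid\varphi_t]$ is increasing in $\varphi_t$. Thus $(f,\sigma)-O_f$ is increasing. It has mean zero, so the FKG inequality in zero field gives the last bound.
\end{proof}

\section{Application: the square-lattice model up to $J=J_c$}

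We begin with the known results that we need. Let $J<J_c$.

\emph{Infinite volume.} The space-time Ising measures converge to a limit $\mu$ that does not depend on the boundary conditions, and the susceptibility is finite~\cite{BG,Bj}. That is, $G(x,\tau)\equiv\mu(\sigma_{(0,0)}\sigma_{(x,\tau)})$ satisfies $\sum_x\int G(x,\tau)\,d\tau<\infty$. The two-point functions of $\T$ converge to $G$, locally uniformly in $\tau$. The Griffiths inequalities give $G(x,\tau)\geq e^{-2|\tau|}G(x,0)$, so that $G(\cdot,0)$ is summable too. We set $g(r)\equiv G((r,0),0)$.

\emph{Reflections.} The measures on $\T$, and $\mu$, are reflection positive with respect to coordinate planes through sites or midpoints of edges. The inequalities of Messager and Miracle-Sol\'e~\cite{MMS} show that $g$ is non-increasing, and that
\begin{equation}\label{eq:MMS}
G(x,\tau)\leq\min\{g(|x|_\infty),\,G(0,\tau)\} \ , \qquad G(x,0)\geq g(|x|_1) \ .
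\end{equation}

From now until the proof of Theorem~\ref{thm:area}, we take $J_c/2\leq J<J_c$. The symbol $\lesssim$ denotes an inequality up to an absolute constant.

\emph{Infrared bound.} On $(\Z/N\Z)^2$, let $\sH$ be $H$ minus its lowest eigenvalue, and set $\hat\sigma_k\equiv N^{-1}\sum_xe^{ik\cdot x}\sigma^3_x$ for momenta $k\in(-\pi,\pi]^2$. The zero-temperature limit of \cite[Theorem 4.1]{DLS} (see also \cite[Sec.~1]{Bj}) reads
\begin{equation}\label{eq:IR}
\|\sH^{-1/2}\hat\sigma_k\Omega\|\lesssim|k|^{-1} \ , \qquad k\neq0 \ .
\end{equation}

\emph{Lieb-Robinson bound.} There is an absolute constant $v_0$ such that, for observables $P,P'$ whose supports are at distance $d$~\cite{HK},
\begin{equation}\label{eq:LR}
\big\|[e^{isH}Pe^{-isH},P']\big\|\lesssim|\supp P|\,\|P\|\,\|P'\|\,e^{v_0|s|-d} \ .
\end{equation}

We add three elementary observations. First, if $\Phi$ is a function of the $\sigma^3_x$, and $\sigma^u$ is $\sigma$ flipped at $u$, then
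\begin{equation}\label{eq:Dirichlet}
\begin{aligned}
\|\sH^{1/2}\Phi\Omega\|^2&=\frac12\sum_{u,\sigma}\Omega(\sigma)\Omega(\sigma^u)|\Phi(\sigma^u)-\Phi(\sigma)|^2\\
&\leq\frac12\sum_u\max_\sigma|\Phi(\sigma^u)-\Phi(\sigma)|^2 \ .
\end{aligned}
\end{equation}
In particular, $\|\sH^{1/2}\hat\sigma_k\Omega\|^2\leq2$.

Secondly, the zero mode is negligible: $N^{-1}\|\hat\sigma_0\Omega\|\to0$ as $N\to\infty$. Indeed, by convexity and translation invariance, its square is at most the mean square of the average spin in any fixed box, and $G(x,0)\to0$ as $|x|\to\infty$.

Thirdly, let $\kappa_m$ be the law of the difference of two independent uniform points in a square of side $m$. It is supported in $|z|_\infty<m$. Its Fourier transform satisfies $0\leq\hat\kappa_m\leq1$ and
\begin{equation}\label{eq:Fejer}
\int\hat\kappa_m(k)\,dk\lesssim m^{-2} \ , \qquad \int\hat\kappa_m(k)\,\frac{dk}{|k|}\lesssim m^{-1} \ ,
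\end{equation}
where the second bound follows from the first by splitting at $|k|=1/m$.

\begin{lemma}\label{lemma:two-point}
For $r\geq1$ and $|\tau|\geq2$,
\[
g(r)\lesssim\frac1r \ , \qquad g(r)-g(r+1)\lesssim\frac1{r^2} \ , \qquad G(0,\tau)\lesssim\frac{\log|\tau|}{|\tau|} \ .
\]
\end{lemma}

\begin{proof}
By Eqs.~\eqref{eq:IR} and~\eqref{eq:Dirichlet}, the Cauchy-Schwarz inequality and $e^{-s}\leq1/s$,
\[
(\hat\sigma_k\Omega,e^{-|\tau|\sH}\hat\sigma_k\Omega)\lesssim\min\{|k|^{-1},|\tau|^{-1}|k|^{-2}\} \ , \qquad k\neq0 \ .
\]
Summing over $k$ and letting $N\to\infty$ gives the last claim. Similarly, Eqs.~\eqref{eq:MMS} and~\eqref{eq:Fejer} give $g(2m)\leq\sum_z\kappa_m(z)G(z,0)\lesssim1/m$. Reflection positivity, applied to the difference of two neighbouring spins, shows that $g$ is convex. Hence $g(r)-g(r+1)\leq2g(\lfloor r/2\rfloor)/r$.
\end{proof}

\subsection{Locality of the double current}

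The first use of Theorem~\ref{thm:flow} is to show that sourceless clusters are rarely large. For $x\in\Z^2$ and an integer $n\geq2$, let
\[
B_n(x)\equiv\{(y,\tau):\ |y-x|_\infty\leq n,\ |\tau|\leq n\} \ .
\]

\begin{lemma}\label{lemma:arm}
We have $\limsup\bP_\T\big(\K(x)\not\subset B_n(x)\big)\lesssim n^{-1/4}$.
\end{lemma}

\begin{proof}
Let $G_*$ be the maximum of $G_\T(x,u)$ over the vertices $u\in B_{2n}(x)$ that lie on a face of $B_n(x)$ or outside $B_n(x)$. By Eq.~\eqref{eq:MMS} and Lemma~\ref{lemma:two-point}, $\limsup G_*\lesssim n^{-1}\log n$.

Let $Q$ be one of the six faces of $B_n(x)$. If $Q$ lies at time $\pm n$, set $a\equiv1_Q$, and let $\mathcal A$ be the event that $\K(x)$ meets $Q$. Otherwise, set $a\equiv\epsilon1_Q$, and let $\mathcal A$ be the event that $\K(x)$ contains a spatial edge with $\n_e>0$ from $Q$ to the outside of the box. In both cases $a(Q)\lesssim n^2$. If $\K(x)$ leaves the box, one of these six events occurs. By Eqs.~\eqref{eq:switch} and~\eqref{eq:Griffiths}, for every $U\ni x$,
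\[
\bP_U(\mathcal A)\lesssim G_*\sum_{y\in Q}a_yG_U(x,y) \ .
\]
Choose marks $M\subset Q$ as in Eq.~\eqref{eq:flow-marks}. Either $x\in D_M$, or $\K(x)$ is a cluster of the double current on $\T\setminus D_M$. Hence, by Lemma~\ref{lemma:O},
\[
\bP_\T(\mathcal A)\lesssim\E_M\Big[\sum_{y\in M}G_\T(x,y)^2+G_*\sum_{y\in Q}a_yG^M(x,y)\Big]
\leq\frac{a(Q)}{t}G_*^2+G_*\langle O_a\sigma_x\rangle \ .
\]
The function $O_a$ is invariant under the reflection in the plane of $Q$. The Cauchy-Schwarz inequality of reflection positivity gives
\[
\langle O_a\sigma_x\rangle^2\leq G_*\langle O_a^2\rangle\leq G_*\,t\,a(Q) \ .
\]
Thus $\limsup\bP_\T(\mathcal A)\lesssim(t^{-1}+t^{1/2}n^{-1/2})\log^2n$, and we take $t=n^{1/3}$.
\end{proof}

\subsection{Polchinski equation in a square at time zero}

We now work at distance $r$ from the cut, where $r\geq r_0$ is a power of two and $r_0$ is a large fixed power of two. The scales are
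\begin{equation}\label{eq:scales}
q\equiv r^{1/1000} \ , \qquad t\equiv q^2 \ , \qquad \ell\in(\tfrac12q^{16},q^{16}] \ , \qquad n\equiv\lceil q^{200}\rceil \ , \qquad m\equiv\lceil r/q^2\rceil \ ,
\end{equation}
with $\ell$ a power of two. We choose $r_0$ so that $\ell\leq n\leq m\leq r/8$.

Let $Q\subset\{r\leq x_1<2r\}$ be a square of side $\ell$ at time zero, with a corner $x_Q$, and set $a\equiv1_Q$. The quantities $\Sigma_t(x,Rx)$ and $O_f$ depend continuously on the law of finitely many spins. They therefore converge to those of $\mu$, for which Lemma~\ref{lemma:O} remains valid.

The next proposition shows that running the flow in this small square improves the infrared bound at the much larger distance $r$.

\begin{proposition}\label{prop:screening}
For the measure $\mu$,
\[
\frac{1}{\ell^2}\sum_{x\in Q}\Sigma_t(x,Rx)\lesssim\frac{1}{qr} \ .
\]
\end{proposition}

\begin{proof}
Write $O_x$ for $O_f$ with $f=1_{\{x\}}$, and set $O\equiv\ell^{-2}\sum_{x\in Q}O_x$. By Lemma~\ref{lemma:O},
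\[
\Sigma_t(x,y)=\mu(O_x\sigma_y) \ , \qquad |O|\leq2 \ , \qquad \mu(O^2)\leq t/\ell^2 \ .
\]

First, we replace $\sigma_{Rx}$ by an average that does not depend on $x$. The reflected function $RO_x$ is $\sigma_{Rx}$ minus an increasing function. Lemma~\ref{lemma:O} then gives
\[
\mu(O_x\,RO_x)\leq\mu(O_x\sigma_{Rx})\leq g(2x_1-1)\lesssim1/r \ .
\]
Let $y=Rx$ and $y'=Rx_Q+z$, with $|z|_\infty<m$. By Eq.~\eqref{eq:MMS},
\[
\mu\big((\sigma_y-\sigma_{y'})R(\sigma_y-\sigma_{y'})\big)\leq g(|y-Ry|_1)+g(|y'-Ry'|_1)-2g(|y-Ry'|_1) \ .
\]
The three arguments are at least $r$ and differ by $O(m)$. By Lemma~\ref{lemma:two-point}, the right-hand side is $O(m/r^2)$. Reflection positivity now gives
\[
|\mu(O_x(\sigma_y-\sigma_{y'}))|\lesssim m^{1/2}r^{-3/2}\lesssim\frac1{qr} \ .
\]
It is therefore enough to prove
\begin{equation}\label{eq:averaged}
\sum_z\kappa_m(z)\,\mu(O\,\sigma_{Rx_Q+z})\lesssim\frac{1}{qr} \ .
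\end{equation}

Secondly, we pass to Fourier space. Regard the fixed function $O$ as an operator on $(\Z/N\Z)^2$, with translates $O^{(z)}$, and set $\hat O_k\equiv N^{-1}\sum_ze^{ik\cdot z}O^{(z)}$. Then
\[
(\Omega,O\sigma^3_y\Omega)=N^{-2}\sum_ke^{-ik\cdot y}(\hat O_k\Omega,\hat\sigma_k\Omega) \ .
\]
The term $k=0$ is at most $2N^{-1}\|\hat\sigma_0\Omega\|$ in absolute value, and vanishes as $N\to\infty$. For $k\neq0$, we separate low and high energies with $p(E)\equiv e^{-\ell E^2/2}$. Set $b(k)\equiv\|\sH^{1/2}p(\sH)\hat O_k\Omega\|^2$. Since $1-p(E)\leq\ell^{1/2}E$ for $E\geq0$,
\[
|(\hat O_k\Omega,\hat\sigma_k\Omega)|\leq b(k)^{1/2}\|\sH^{-1/2}\hat\sigma_k\Omega\|+\ell^{1/2}\|\sH^{1/2}\hat O_k\Omega\|\,\|\sH^{1/2}\hat\sigma_k\Omega\| \ .
\]
Flipping one spin changes $\hat O_k$ by at most $4\ell^2/N$. By Eqs.~\eqref{eq:IR} and~\eqref{eq:Dirichlet},
\begin{equation}\label{eq:Fourier}
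|(\hat O_k\Omega,\hat\sigma_k\Omega)|\lesssim\frac{b(k)^{1/2}}{|k|}+\ell^{5/2} \ .
\end{equation}

Thirdly, we estimate $b(k)$. Let $\bar O$ be the average of $e^{isH}Oe^{-isH}$ over a centred Gaussian time $s$ of variance $\ell$. It is self-adjoint, and $\bar O\Omega=p(\sH)O\Omega$. By translation invariance, $b(k)+b(-k)=\sum_ze^{ik\cdot z}d(z)$, where
\[
d(z)\equiv2\operatorname{Re}\,(\bar O\Omega,\sH\bar O^{(z)}\Omega)=\big(\Omega,[\bar O,[H,\bar O^{(z)}]]\,\Omega\big) \ .
\]
Since $2Ep(E)^2\leq\ell^{-1/2}$, the first expression gives $|d(z)|\leq\ell^{-1/2}\|O\Omega\|^2$. We use this for $|z|_\infty\leq(v_0^2+3)\ell$. For larger $z$ we use the second expression. The operator $[H,O^{(z)}]$ is supported in $Q+z$ and has norm $O(\ell^2)$. Averaging Eq.~\eqref{eq:LR} over the two Gaussian times gives
\[
|d(z)|\lesssim\ell^4e^{(v_0^2+1)\ell-|z|_\infty} \ ,
\]
and these terms sum to $O(e^{-\ell})$. As $b\geq0$, we conclude that
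\[
\limsup_{N\to\infty}\ \max_kb(k)\lesssim\ell^{3/2}\mu(O^2)+e^{-\ell}\lesssim t\,\ell^{-1/2} \ .
\]

Finally, by Eqs.~\eqref{eq:Fourier} and~\eqref{eq:Fejer}, the left-hand side of Eq.~\eqref{eq:averaged} is at most a constant times
\[
\frac{t^{1/2}\ell^{-1/4}}{m}+\frac{\ell^{5/2}}{m^2}\lesssim\frac{1}{qr}+\frac{q^{44}}{r^2}\lesssim\frac1{qr} \ . \qedhere
\]
\end{proof}

\subsection{Odd clusters through a square and proof of Theorem \ref{thm:area}}

It remains to transfer these estimates from the torus to the measures $\nu_U$, which have no translation invariance. We keep the scales of Eq.~\eqref{eq:scales}, and call $Q$ \emph{good} if $\{y:|y-x_Q|_\infty\leq2n\}\subset A$.

\begin{proposition}\label{prop:square}
For every good square $Q$,
\[
\limsup\ \sup_{0<\lambda\leq1}\bE_\lambda\big[\nu_{\Gamma_0\setminus Y}(\K_*\cap Q\neq\emptyset)\big]\lesssim\frac{\ell^2}{qr} \ .
\]
\end{proposition}

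\begin{proof}
Let $B\equiv B_{2n}(x_Q)$. It induces the same graph in $\Gamma_0$ and in $\T$, and no twisted edge meets it. Let $G_*$ now denote the maximum of $G_\T(v,\theta u)$ over $u,v\in B_{2n+1}(x_Q)$. By Eq.~\eqref{eq:MMS} and Lemma~\ref{lemma:two-point}, $\limsup G_*\lesssim1/r$.

Consider first the event $Y\cap B\neq\emptyset$. An odd cluster that meets $B$ contains a vertex of $B$ at an integer time, or a spatial edge with $\n_e>0$ and an endpoint in $B$. Otherwise it would be a temporal segment, which has no flux. There are $O(n^3)$ such vertices, and $O(n^3/\epsilon)$ such edges, each of coupling $\epsilon J$. By Eqs.~\eqref{eq:Y} and~\eqref{eq:nu}, the event has probability $O(n^3G_*)$. Since $\nu_U(\K_*\cap Q\neq\emptyset)\leq\ell^2G_*$ for every $U$, it contributes $O(n^3\ell^2G_*^2)$.

Now let $U\supset B$. For every set of marks $M\subset Q$,
\begin{equation}\label{eq:split}
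\nu_U(\K_*\cap Q\neq\emptyset)\leq|M|\,G_*+\sum_{x\in Q}\nu_U(x\in\K_*,\ \K_*\cap M=\emptyset) \ .
\end{equation}
In the last term, all the clusters that meet $M$ are even. We sum over their union $D$ and apply Eq.~\eqref{eq:nu} in $U\setminus D$. This gives
\[
\nu_U(x\in\K_*,\ \K_*\cap M=\emptyset)=\sum_D\pi_U(D)\,\tilde G_{U\setminus D}(x,Rx) \ ,
\]
where $\pi_U$ is the law of $D_M$ under the probability measure $\w(\n)/\tilde Z(U)$ on the sourceless currents on $U$ without odd clusters.

We compare $\pi_U$ with the law of $D_M$ on the torus. If $D\subset B$, every cluster in $D$ is even, so that $\pi_U(D)=W_M(D)\tilde Z(U\setminus D)/\tilde Z(U)$. Two applications of Eq.~\eqref{eq:Griffiths}, and the invariance of $\T$ under $\theta$, give
\[
\frac{\tilde Z(U\setminus D)}{\tilde Z(U)}\geq\frac{Z(\T\setminus(D\cup\theta D))}{Z(\T\setminus D)}\,\frac{Z(\T\setminus D)}{Z(\T)}\geq\left(\frac{Z(\T\setminus D)}{Z(\T)}\right)^2 \ .
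\]
By Eq.~\eqref{eq:law-D}, $\pi_U(D)\geq\bP_\T(D_M=D)$ for every $D\subset B$. Both sides are probability distributions. Hence $\pi_U$ is the sum of $\bP_\T(D_M=D)1\{D\subset B\}$ and a non-negative measure of mass $\bP_\T(D_M\not\subset B)$. Since $\tilde G_{U\setminus D}\leq G_{\T\setminus D}\leq G_\T$, it follows that
\[
\nu_U(x\in\K_*,\ \K_*\cap M=\emptyset)\leq G^M(x,Rx)+G_*\sum_{y\in Q}\bP_\T\big(\K(y)\not\subset B_n(y)\big) \ ,
\]
with $G^M$ computed on $\T$. The right-hand side does not depend on $U$.

Insert this in Eq.~\eqref{eq:split} and average over the marks of Eq.~\eqref{eq:flow-marks}, for which $\E_M|M|\leq\ell^2/t$. By Prop.~\ref{prop:screening} and Lemma~\ref{lemma:arm}, the quantity in the statement is at most a constant times
\[
\frac{\ell^2}{r}\left(\frac{n^3}{r}+\frac1t+\frac1q+\frac{\ell^2}{n^{1/4}}\right) \ .
\]
By Eq.~\eqref{eq:scales}, each term in the bracket is $O(1/q)$.
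\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:area}]
It suffices to treat $\alpha=1/2$. For fixed $A$, the ground state is continuous in $J$, so we may assume $J<J_c$. Note that at most $|\partial A|$ rows of $\Z^2$ meet $A$.

If $J\leq J_c/2$, then $g$ is bounded by its value at $J_c/2$, which is summable. The claim then follows from Eq.~\eqref{eq:crude}.

Let $J_c/2\leq J<J_c$. For each power of two $r\geq r_0$, tile the strip $\{r\leq x_1<2r\}$ by squares of side $\ell$. Let $A'$ be the set of sites of $A$ that lie in no good square. Since $\K_*$ meets $A\times\{0\}$,
\[
\nu_U(1)\leq\sum_{x\in A'}G_\T(x,Rx)+\sum_{Q\text{ good}}\nu_U(\K_*\cap Q\neq\emptyset) \ .
\]
We insert this bound, which has a fixed finite number of terms, in Eq.~\eqref{eq:decomposition}, and take the limit using Prop.~\ref{prop:FK}.

The sites with $x_1<r_0$ contribute at most $r_0|\partial A|$. A site of $A'$ in the strip at scale $r$ lies within distance $3n$ of an edge of $\partial A$. There are $O(n^2|\partial A|)$ such sites, and each contributes $O(1/r)$ by Lemma~\ref{lemma:two-point}. The same strip contains at most $r|\partial A|/\ell^2$ good squares, and each contributes $O(\ell^2/(qr))$ by Prop.~\ref{prop:square}. Altogether,
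\[
S_{1/2}(\rho_A)\lesssim|\partial A|\Big(r_0+\sum_{r=2^j\geq r_0}\big(r^{-3/5}+r^{-1/1000}\big)\Big)\lesssim|\partial A| \ . \qedhere
\]
\end{proof}

\begin{remark}
The bound persists, with the same constant, if a longitudinal field $-h\sum_x\sigma^3_x$ is added to $H$. By symmetry we may take $h\geq0$, and Prop.~\ref{prop:FK} holds with the same proof. Watanabe \cite[Theorem D(ii)]{W} shows that, in a non-negative field, the magnetisation at a vertex of a finite cover is at least that at its image in the base graph. Hence $Z(\Gamma_0)^2/Z(\Gamma)$ is non-increasing in $h$.
\end{remark}

\begin{thebibliography}{99}

\bibitem{A} M. Aizenman, \emph{Geometric analysis of $\varphi^4$ fields and Ising models}, Commun. Math. Phys. 86 (1982), 1--48.

\bibitem{ADC} M. Aizenman and H. Duminil-Copin, \emph{Marginal triviality of the scaling limits of critical 4D Ising and $\phi^4_4$ models}, Ann. of Math. 194 (2021), 163--235.

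\bibitem{ADTW} M. Aizenman, H. Duminil-Copin, V. Tassion, and S. Warzel, \emph{Emergent planarity in two-dimensional Ising models with finite-range interactions}, Invent. Math. 216 (2019), 661--743.

\bibitem{AF} M. Aizenman and R. Fern\'andez, \emph{On the critical behavior of the magnetization in high-dimensional Ising models}, J. Stat. Phys. 44 (1986), 393--454.

\bibitem{BBD} R. Bauerschmidt, T. Bodineau, and B. Dagallier, \emph{Stochastic dynamics and the Polchinski equation: an introduction}, Probab. Surv. 21 (2024).

\bibitem{Bj} J. E. Bj\"ornberg, \emph{Infrared bound and mean-field behaviour in the quantum Ising model}, Commun. Math. Phys. 323 (2013), 329--366.

\bibitem{BG} J. E. Bj\"ornberg and G. R. Grimmett, \emph{The phase transition of the quantum Ising model is sharp}, J. Stat. Phys. 136 (2009), 231--273.

\bibitem{BC} F. G. S. L. Brand\~ao and M. Cramer, \emph{Entanglement area law from specific heat capacity}, Phys. Rev. B 92 (2015), 115134.

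\bibitem{CC} P. Calabrese and J. Cardy, \emph{Entanglement entropy and quantum field theory}, J. Stat. Mech. (2004), P06002.

\bibitem{CEP} M. Cramer, J. Eisert, and M. B. Plenio, \emph{Statistics dependence of the entanglement entropy}, Phys. Rev. Lett. 98 (2007), 220603.

\bibitem{DA} E. D'Angelo, \emph{Renormalization group bounds on Araki relative entropy}, arXiv preprint, September 2026.

\bibitem{ECP} J. Eisert, M. Cramer, and M. B. Plenio, \emph{Area laws for the entanglement entropy}, Rev. Mod. Phys. 82 (2010), 277--306.

\bibitem{EM} A. El Alaoui and A. Montanari, \emph{An information-theoretic view of stochastic localization}, IEEE Trans. Inf. Theory 68 (2022), 7423--7426.

\bibitem{GA} S. J. Garratt and D. A. Abanin, \emph{Quantum matter is weakly entangled at low energies}, arXiv:2604.14143.

\bibitem{GOS} G. R. Grimmett, T. J. Osborne, and P. F. Scudo, \emph{Bounded entanglement entropy in the quantum Ising model}, J. Stat. Phys. 178 (2020), 281--296.

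\bibitem{H} M. B. Hastings, \emph{An area law for one-dimensional quantum systems}, J. Stat. Mech. (2007), P08024.

\bibitem{HK} M. B. Hastings and T. Koma, \emph{Spectral gap and exponential decay of correlations}, Commun. Math. Phys. 265 (2006), 781--804.

\bibitem{IM} S. Inglis and R. G. Melko, \emph{Entanglement at a two-dimensional quantum critical point: a $T=0$ projector quantum Monte Carlo study}, New J. Phys. 15 (2013), 073048.

\bibitem{KLS} T. Kennedy, E. H. Lieb, and B. S. Shastry, \emph{Existence of N\'eel order in some spin-1/2 Heisenberg antiferromagnets}, J. Stat. Phys. 53 (1988), 1019--1030.

\bibitem{Ku} T. Kuwahara, \emph{The R\'enyi area law conjecture is false below $\alpha=1$ in high dimensions}, arXiv:2610.15199.

\bibitem{MMS} A. Messager and S. Miracle-Sol\'e, \emph{Correlation functions and boundary conditions in the Ising ferromagnet}, J. Stat. Phys. 17 (1977), 245--262.

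\bibitem{MFS} M. A. Metlitski, C. A. Fuertes, and S. Sachdev, \emph{Entanglement entropy in the $O(N)$ model}, Phys. Rev. B 80 (2009), 115122.

\bibitem{OAI} OpenAI, \emph{A two-dimensional area law from a global spectral gap}, preprint, September 2026, github.com/openai/math.

\bibitem{arm} \emph{Polynomial one-arm decay for the critical Ising model in dimension three}, arXiv:2612.12311.

\bibitem{Ru} N. Ruozzi, \emph{The Bethe partition function of log-supermodular graphical models}, Adv. Neural Inf. Process. Syst. 25 (2012).

\bibitem{SM} B. Swingle and J. McGreevy, \emph{Area law for gapless states from local entanglement thermodynamics}, Phys. Rev. B 93 (2016), 205120.

\bibitem{VWPC} F. Verstraete, M. M. Wolf, D. P\'erez-Garc\'ia, and J. I. Cirac, \emph{Criticality, the area law, and the computational power of projected entangled pair states}, Phys. Rev. Lett. 96 (2006), 220601.

\bibitem{W} Y. Watanabe, \emph{A covering conjecture for the first Lee-Yang zero of the ferromagnetic Ising model}, arXiv:2612.02542.

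\end{thebibliography}

\end{document}
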